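# Directed diffusion-limited aggregation has full dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that directed diffusion-limited aggregation in any dimension $d\ge2$ is not fractal: the cluster of $N$ particles has diameter of order $N^{1/d}$, and the infinite cluster has positive density. In the plane the best previous upper bound was $N^{2/3}$. The same result holds for nearest-neighbour DLA on $\mathbb Z^d$ with a strong drift. We also find the finish time of DLA on all regular layered graphs with log-concave layer sizes, with exact asymptotics on the Boolean lattice.

## 1. Introduction

In diffusion-limited aggregation (DLA) [WS], random walkers arrive one at a time and stick to a growing cluster. The basic question is how the size of the cluster depends on the number of particles. Cooper and Frieze [CF] study particles that are driven downward through a layered graph, and they answer the question for trees and complete multipartite layers. We answer it when the layers are Euclidean lattices.

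### The model

Write $x=(\bar x,h(x))\in\mathbb Z^{d-1}\times\mathbb Z$, and call $h(x)$ the height of $x$. Let $q$ be a finitely supported probability measure on $\mathbb Z^d$ with $\mu=\sum_s q(s)h(s)>0$.

Particles are released uniformly from far above the cluster and take steps $-s$, where $s$ has law $q$. As in [CF, FP, Ma], a particle halts when it first tries to step onto the cluster. Particles that miss the cluster are discarded.

Let $\mathrm{Es}_A(x)$ be the probability that a walk with step law $q$, started at $x$, never visits $A$. It is zero for $x\in A$. By path reversal, the site added to a cluster $A$ is $x$ with probability proportional to
$$\sum_{y\in A}q(x-y)\,\mathrm{Es}_A(x).\tag{1}$$
We take (1) as the definition. Start from $\mathcal C_1=\{0\}$, and let $\mathcal C_N$ be the cluster with $N$ sites. We treat two families, in every dimension $d\ge 2$.

- **(D) Directed DLA.** The law $q$ is uniform on $S\times\{1\}$, where $S=-S$ is any finite subset of $\mathbb Z^{d-1}$ spanning $\mathbb R^{d-1}$. Put $n=|S|\ge2$. Here $\mu=1$. The case $d=2$, $S=\{\pm1\}$ is directed DLA on the square lattice, as defined by Martineau [Ma].
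- **(B) Biased nearest-neighbour DLA.** The law $q$ is supported on the unit vectors, $q(\mathbf e_i)=q(-\mathbf e_i)>0$ for $i<d$, and $\mu=q(\mathbf e_d)-q(-\mathbf e_d)\ge 7/8$.

### Previous results

For DLA without drift, Kesten [K1, K2] bounded the radius by $O(N^{2/(d+1)})$, with a logarithmic correction when $d=3$. The true exponent is unknown in every dimension $d\ge2$. See Dembo and Junge [DJ] for the current state of that problem.

For planar directed DLA, Martineau [Ma] adapted Kesten's argument. Up to constants, this places the height between $N^{1/2}$ and $N^{2/3}$, and the width between $N^{1/3}$ and $N^{1/2}$. He conjectured a limit shape with non-empty interior. He called linear growth of both height and width in continuous time "step 0" towards this conjecture, and left it open.

Simulations going back to Meakin [Me] indicate that drift makes DLA non-fractal. Exact exponents or positive density have been proved for other models: planar aggregation of particles moving in straight lines [BW], the stationary Hastings–Levitov model [BPT], and DLA in the hyperbolic plane [E].

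### New results

**Theorem 1.** *In cases (D) and (B) there are constants $c,C,R>0$, depending only on $q$, such that for all large $N$ the following hold with probability at least $1-\exp(-cN^{1/d})$.*

1. *Every $x\in\mathcal C_N$ satisfies $\|x\|\le CN^{1/d}$.*
2. *For every $a\in\mathbb Z^{d-1}$ with $\|a\|\le cN^{1/d}$, the vertical tube $\{x:\|\bar x-a\|\le R\}$ contains at least $cN^{1/d}$ sites of $\mathcal C_N$.*

By Borel–Cantelli, both statements almost surely hold for all large $N$. Hence the extent of $\mathcal C_N$ in every direction is of order $N^{1/d}$. The infinite cluster has order $r^d$ sites within distance $r$ of the origin, and every subsequential Hausdorff limit of $N^{-1/d}\mathcal C_N$ has positive volume.

The proof also gives the continuous-time statement, and so settles Martineau's step 0. To my knowledge, this is the first determination of the growth exponent for external aggregation of random walks on a Euclidean lattice of dimension at least two.

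Our second result concerns the finite layers model of [CF]. The graph has layers $0,\dots,k$ of sizes $N_0,\dots,N_k$, with $N_0=N_k=1$. Layer $0$ is the sink, which is initially occupied. Particles walk down from the source in layer $k$ and halt as above. The finish time $t_f$ is the number of particles needed to occupy the source.

Call the graph *regular* if the unstopped walk is uniformly distributed in each layer. This holds whenever consecutive layers are joined by biregular bipartite graphs. Define $\tau\ge1$ and $T$ by
$$\prod_l\max(1,N_l/\tau)=\tau,\qquad T=\sum_l\min(N_l,\tau).$$
The first equation has a unique solution, since its left side is continuous and non-increasing in $\tau$.

**Theorem 2.** *Consider regular layered graphs with $N_l^2\ge N_{l-1}N_{l+1}$ for $0<l<k$.*

*(a) We have $\mathbb E t_f\le 6T$, and $\mathbb P(t_f\le xT)\le 8ex$ for all $x>0$.*

*(b) Let $r=\#\{l:N_l>\tau\}$. Along any sequence of graphs with $r\to\infty$ and $\sum_l\min(N_l/\tau,\tau/N_l)=o(r)$, we have $t_f/T\to1/e$ in probability.*

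*(c) On the Boolean lattice $\{0,1\}^k$, with $b=(3\log2)^{1/3}$, with high probability*
$$t_f=(1+o(1))\,\frac be\sqrt{\frac2\pi}\;k^{1/6}\,2^k\exp\!\Big(-\frac{b^2}{2}k^{1/3}\Big).$$

Part (a) covers all three families of [CF], with no restriction on their parameters. Frieze and Pegden [FP] described the bottom and top of the Boolean lattice, but their results do not reach the middle layers. Part (c) gives the size of the final cluster and shows that it is $o(2^k)$. On binary trees, sharp asymptotics for a closely related model are due to Janson [J].

### Idea of the proof of Theorem 1

Let a steep cone, opening upward, rest on the cluster. Its apex is never above the top of the cluster, so path counting bounds its speed by an explicit constant $v$. We show that while the point of contact is far from the axis, the cluster pushes the cone up at an average speed strictly greater than $v$. The contact must therefore be near the axis for a positive fraction of the time, and this deposits a linear number of particles there.

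The difficulty is that other sites may screen the point of contact. However, a site that screens it effectively is itself close to the cone, and it grows too. Following a weighted mean of the two leading sites turns this observation into an inequality valid for every cluster.

Touching by test functions is borrowed from viscosity methods for PDE. Keeping only a few leaders is in the spirit of branching walks with selection [BD].

## 2. Continuous time and a speed limit

Give each pair $(y,s)$ a Poisson clock of rate $q(s)$. When it rings and $y$ belongs to the current cluster $A$, add $y+s$ with probability $\mathrm{Es}_A(y+s)$. The resulting process $(A_t)$ has generator
$$\mathcal LF(A)=\sum_s q(s)\sum_{y\in A}\mathrm{Es}_A(y+s)\,[F(A\cup\{y+s\})-F(A)].$$
The total rate is at most $|A|$, so there is no explosion. The jump chain is (1).

We condition on $\mathcal C_2$ and start from $A_0=\mathcal C_2$. Below, a *cluster* is a finite set of at least two sites, connected by steps in $\pm\operatorname{supp}q$.

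Fix the following constants.

| | $\alpha$ | $\beta$ | $\kappa$ | $v$ |
|---|---|---|---|---|
| (D) | $\frac{n+2}{n+3}$ | $\frac1{n+3}$ | $\frac{49}{18}-\frac1n$ | $e-\frac1n$ |
| (B) | $1$ | $0$ | $1+\mu$ | $1/\log(1+\mu)$ |

In both cases
$$\kappa\mu>v.\tag{2}$$
In (D) this is the inequality $49/18=2.722\ldots>e$. In (B), the function $\mu(1+\mu)\log(1+\mu)$ is increasing and exceeds $1.03$ at $\mu=7/8$.

**Lemma 3.** *Let $v'>v$. Outside an event of probability exponentially small in $t$, every site of $A_t$ has height at most $v't$ and is within $3t$ steps of $A_0$.*

*Proof.* Every site of $A_t$ is the end of a self-avoiding path from $A_0$ whose clocks ring in order during $[0,t]$. For a given path with steps $s_1,\dots,s_k$, and any $\lambda>0$, this has probability at most
$$e^{\lambda t}\prod_i\frac{q(s_i)}{q(s_i)+\lambda}.$$
Put $m(\theta,\lambda)=\sum_s e^{\theta h(s)}q(s)/(q(s)+\lambda)$. Since $m(0,2)\le1/2$, paths of length at least $3t$ contribute $O(e^{2t}2^{-3t})$, which is exponentially small.

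Take $\theta=1$ in (D) and $\theta=\log(1+\mu)$ in (B). In (D) we have $m(\theta,\theta v)=1$. In (B), with $q_+=q(\mathbf e_d)\ge\mu$,
$$m(\theta,\theta v)\le\frac{(1+\mu)q_+}{1+q_+}+1-q_+\le1.$$
Choose $\lambda\in(\theta v,\theta v')$, so that $m(\theta,\lambda)<1$. Paths ending above height $v't$ contribute
$$O\Big(e^{(\lambda-\theta v')t}\sum_k m(\theta,\lambda)^k\Big),$$
which is also exponentially small. ∎

## 3. A potential function

Give $\mathbb R^{d-1}$ the inner product for which
$$\sum_s q(s)\langle \bar s,\xi\rangle^2=|\xi|^2\quad\text{for all }\xi.$$
Let $D=\max\{|\bar s|:q(s)>0\}$, so $D\ge1$. In both cases $q$ is invariant under $(\bar s,h)\mapsto(-\bar s,h)$.

Fix $a\in\mathbb Z^{d-1}$. Let $\gamma>0$ be small in terms of $q$. In Sections 3 and 4, implicit constants depend only on $q$. Define
$$\varepsilon=\frac{\gamma/2+3D\gamma^2}{\mu},\qquad \rho(\xi)=\sqrt{\gamma^{-8}+|\xi-a|^2},$$
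$$\varphi(x)=\varepsilon h(x)-\rho(\bar x),\qquad \varphi_w(x)=\varphi(x)-\gamma^2|\bar x-w|\quad(w\in\mathbb R^{d-1}).$$
The level sets of $\varphi$ are the cones, with rounded tips. The extra term in $\varphi_w$ will keep the leading sites in a region where $\nabla\rho$ is almost constant.

We have $|\nabla\rho|\le1$, and $\nabla\rho$ is $\gamma^4$-Lipschitz. So for every site $x$ and step $s$,
$$\big|\varphi_w(x+s)-\varphi_w(x)-\varepsilon h(s)+\langle\nabla\rho(\bar x),\bar s\rangle\big|\le2D\gamma^2.\tag{3}$$
In particular, one step changes $\varphi_w$ by at most $2D$.

Let $\pi_A(x,z)$ be the probability that $z$ is the first site of $A$ visited by the $q$-walk from $x$, counting time $0$.

**Lemma 4.** *For all $A,w,x$ and every real $b$,*
$$\mathrm{Es}_A(x)\ge1-e^{-\gamma(\varphi_w(x)-b)}-\gamma\sum_{z\in A}\pi_A(x,z)(\varphi_w(z)-b)^+.$$

*Proof.* By (3) and the symmetry of $q$,
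$$\begin{aligned}\sum_s q(s)e^{-\gamma(\varphi_w(x+s)-\varphi_w(x))}&\le e^{2D\gamma^3}\sum_s q(s)e^{-\gamma\varepsilon h(s)}\cosh\big(\gamma\langle\nabla\rho(\bar x),\bar s\rangle\big)\\&\le e^{2D\gamma^3}\big(1-\gamma\varepsilon\mu+\gamma^2/2+O(\gamma^4)\big)\le1.\end{aligned}$$
Thus $e^{-\gamma\varphi_w}$ is a nonnegative supermartingale along the walk. Optional stopping gives
$$\sum_z\pi_A(x,z)e^{-\gamma(\varphi_w(z)-b)}\le e^{-\gamma(\varphi_w(x)-b)}.$$
Now use $e^{-t}\ge1-t^+$ and $\sum_z\pi_A(x,z)=1-\mathrm{Es}_A(x)$. ∎

For a cluster $A$, let $M_1\ge M_2$ be the two largest values of $\varphi_w$ on $A$, counted with multiplicity. Define
$$\Phi_w(A)=\alpha M_1+\beta M_2,\qquad \Phi(A)=\max_w\Phi_w(A).$$
The maximum exists because $\Phi_w(A)$ is continuous in $w$ and tends to $-\infty$ as $|w|\to\infty$.

Every site of $A$ has a neighbour in $A$, so $M_1-M_2\le2D$. It follows that one growth step increases each of $M_1$, $M_2$ and $\Phi$ by an amount in $[0,2D]$. Taking $w$ to be the horizontal position of a maximizer of $\varphi$ gives the lower bound in
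$$\max_A\varphi-2D\le\Phi(A)\le\max_A\varphi\le\varepsilon\max_Ah.\tag{4}$$

**Until the end of Section 4, fix a cluster $A$ and a point $w$ attaining $\Phi(A)$.** Let $y_1\ne y_2$ be sites attaining $M_1$ and $M_2$.

By (4), $M_1\ge\max_A\varphi-2D$, and hence $M_2\ge\max_A\varphi-4D$. Suppose that $y\in A$ satisfies $\varphi_w(y)\ge M_2-D$. Then $\gamma^2|\bar y-w|=\varphi(y)-\varphi_w(y)\le5D$. Together with (3) and the Lipschitz bound on $\nabla\rho$, this gives
$$|\bar y-w|\le5D\gamma^{-2},\qquad \varphi_w(y+s)-\varphi_w(y)=\varepsilon h(s)-\langle\nabla\rho(w),\bar s\rangle+O(\gamma^2).\tag{5}$$

## 4. The main inequality

**Proposition 5.** *Uniformly over clusters $A$ and points $a$,*
$$\mathcal L\Phi(A)\ge\tfrac12\gamma\kappa\,|\nabla\rho(w)|^2-O(\gamma^2).$$

We treat each step $s$ separately. Put $\eta_s=-\langle\nabla\rho(w),\bar s\rangle-\gamma$, and fix a step with $\eta=\eta_s>0$. Then $\eta\le D$ and $\bar s\ne0$. In particular, $h(s)=1$ in (D) and $h(s)=0$ in (B).

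Measure values of $\varphi_w$ in units of $\eta$, by setting
$$b=M_2-\eta,\qquad u(z)=\frac{(\varphi_w(z)-b)^+}{\eta}\quad(z\in A),\qquad g=\frac{M_1-M_2}{\eta}.$$
Thus $u(y_1)=1+g$, $u(y_2)=1$, and $u\le1$ on $A\setminus\{y_1\}$.

Call $y\in A$ *active* if $u(y)>0$. For active $y$, (5) gives
$$\varphi_w(y+s)\ge\varphi_w(y)+\eta=M_2+\eta u(y)>M_2.\tag{6}$$
Consequently:

> (V) If $y$ is active, then $y+s$ is vacant unless $y+s=y_1$. In that case $u(y)\le g$.

For active $y$ define
$$G(y)=\alpha\,(u(y)-g)^++\beta\min(u(y),g),$$
$$H(y)=\Big(1+u(y)-\sum_z\pi_A(y+s,z)u(z)\Big)^+.$$
Here $G$ measures the gain in $\Phi$ when $y+s$ is added, and $H$ measures the rate at which it is added.

**Lemma 6.** *There is a set $J$ of $O(1)$ active sites with $\sum_{y\in J}G(y)H(y)\ge\kappa$.*

*Proof in case (B).* The $q$-walk stays strictly above its initial height at all positive times with probability $\mu$. So if $y+s$ is vacant, then $\pi_A(y+s,\cdot)$ gives mass at most $1-\mu$ to sites of height at most $h(y)$.

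Let $u'$ be the largest value of $u$ among sites strictly higher than $y_1$, or $0$ if there are none. If $h(y)\ge h(y_1)$ and $u(y)>g$, then (V) yields
$$\sum_z\pi_A(y+s,z)u(z)\le u'+(1-\mu)(1+g-u').$$
Hence $H(y_1)\ge1+\mu(1+g-u')$, while $G(y_1)=1$.

If $u'\le g$, take $J=\{y_1\}$. Otherwise add a site $z$, higher than $y_1$, with $u(z)=u'$. It has $G(z)=u'-g$ and $H(z)\ge\mu$. In either case the sum is at least $1+\mu$. ∎

*Proof in case (D).* The measure $\pi_A(y+s,\cdot)$ is supported on sites strictly higher than $y$. If $y+s$ is vacant, it gives each site mass at most $1/n$. Indeed, the walk can visit a given site at only one time, and it must then take one specified step.

Let $Y$ be the set of active sites strictly higher than $y_1$. Let $u_1\ge\dots\ge u_{n+1}$ be the $n+1$ largest values of $u$ on $Y$, attained at distinct sites $z_j$. If $Y$ has fewer than $n+1$ sites, pad the list with zeros; the missing sites contribute zero to the sums below. If $y_2\in Y$, choose $z_1=y_2$. Let $J$ consist of $y_1$, $y_2$ and the $z_j$.

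By (V), $y+s$ is vacant for every $y\in Y\cup\{y_1\}$. The bound $1/n$ therefore gives
$$H(y_1)\ge2+g-\frac1n\sum_{j\le n}u_j,\qquad H(z_j)\ge1+\frac1n\sum_{i=1}^{n+1}(u_j-u_i).\tag{7}$$
So for every non-decreasing function $\psi$ on $[0,\infty)$ with $\psi(0)=0$,
$$\sum_j\psi(u_j)H(z_j)\ge\sum_j\psi(u_j)+\frac1n\sum_{i<j}\big(\psi(u_i)-\psi(u_j)\big)(u_i-u_j).\tag{8}$$
Every term on the right is nonnegative.

Put $f(t)=(t-g)^+$ and $\ell(t)=\min(t,g)$, and define
$$F=\frac1n\sum_{j\le n}f(u_j),\qquad L=\frac1n\sum_{j\le n}\ell(u_j),$$
$$Q_1=\sum_{y\in J}f(u(y))H(y),\qquad Q_2=\sum_{y\in J}\ell(u(y))H(y).$$
We must bound $Q=\alpha Q_1+\beta Q_2$ from below. Note that $F+L\le1$, $L\le g$ and $\alpha=(n+2)\beta$. By (7), $H(y_1)\ge2+g-F-L\ge 1+g$. Applying (8) to $\ell$ gives
$$Q_2\ge g(1+g)+nL.\tag{9}$$

**Suppose $g\ge1$.** Then $F=0$, so $Q_1\ge3-L$ and $Q_2\ge2+nL$. Since $L\le1$ and $\alpha>n\beta$,
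$$Q\ge2\alpha+(n+2)\beta=3\alpha.$$

**Suppose $g<1$.** Put $p=1-g=f(1)$. We claim that
$$\sum_{y\in J\setminus\{y_1\}}f(u(y))H(y)\ge F+p(1-g/n).\tag{10}$$

First let $y_2\notin Y$. By (V), $y_2+s$ is vacant, so $\pi_A(y_2+s,y_1)\le1/n$. As $u\le1$ off $y_1$, we get $H(y_2)\ge1-g/n$. Thus $y_2$ contributes at least $p(1-g/n)$. By (8), the $z_j$ contribute at least $nF\ge F$.

Now let $y_2\in Y$, so that $u_1=1$. Write $f_j=f(u_j)\in[0,p]$. Since $f$ is $1$-Lipschitz,
$$(p-f_j)(1-u_j)\ge(p-f_j)^2\ge\tfrac34p^2-pf_j\ge\tfrac34p^2-f_j.$$
Keep only the $n$ pairs with $i=1$ in (8). As $n\ge2$, the left side of (10) is at least
$$p+\tfrac34p^2+\Big(1-\frac1n\Big)\sum_{j\ge2}f_j\ \ge\ p+\frac{p^2}n+\frac1n\sum_{j\ge2}f_j\ \ge\ p+\frac{p^2-p}n+F.$$
Since $p^2-p=-pg$, this proves (10).

Adding the contribution of $y_1$ to (10) gives
$$Q_1\ge2+g-L+(1-g)(1-g/n).$$
Combine this with (9). The coefficient of $L$ is $n\beta-\alpha<0$, so we may replace $L$ by $g$:
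$$\begin{aligned}Q&\ge\alpha\big[2+(1-g)(1-g/n)\big]+\beta\big[g+g^2+ng\big]\\&=3\alpha-g(1-g)\Big(\frac\alpha n+\beta\Big).\end{aligned}$$

**For all $g$** we therefore have
$$Q\ge3\alpha-\frac14\Big(\frac\alpha n+\beta\Big)=3-\frac1n-\frac{5(n-1)}{2n(n+3)}\ge3-\frac1n-\frac5{18}=\kappa.$$
The last inequality is equivalent to $(n-3)^2\ge0$. ∎

*Proof of Proposition 5.* Fix $s$ with $\eta=\eta_s>0$. Let $y$ be active and put $x=y+s$.

By (6), $\varphi_w(x)-b\ge\eta(1+u(y))$. Also $\eta(1+u(y))\le2\eta+M_1-M_2\le4D$. Lemma 4, the inequality $1-e^{-t}\ge t-t^2/2$, and the nonnegativity of $\mathrm{Es}_A$ give
$$\mathrm{Es}_A(x)\ge\gamma\eta H(y)-8D^2\gamma^2.$$

Inserting the value $M_2+\eta u(y)$ raises $M_1$ by $\eta(u(y)-g)^+$ and raises $M_2$ by $\eta\min(u(y),g)$. So if $x$ is vacant, (6) gives
$$\Phi(A\cup\{x\})-\Phi(A)\ge\Phi_w(A\cup\{x\})-\Phi_w(A)\ge\eta G(y).$$
If $x$ is occupied, then $\mathrm{Es}_A(x)=0$. In both cases, since $\eta G(y)\le3D$,
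$$\mathrm{Es}_A(x)\,[\Phi(A\cup\{x\})-\Phi(A)]\ge\mathrm{Es}_A(x)\,\eta G(y)\ge\gamma\eta^2G(y)H(y)-O(\gamma^2).$$

All terms of $\mathcal L\Phi(A)$ are nonnegative. For each $s$ with $\eta_s>0$, keep only the sites supplied by Lemma 6. This yields
$$\mathcal L\Phi(A)\ge\gamma\kappa\sum_sq(s)(\eta_s^+)^2-O(\gamma^2).$$
By the symmetry of $q$ and the choice of inner product, the sum equals $\frac12|\nabla\rho(w)|^2-O(\gamma)$. ∎

## 5. Proof of Theorem 1

Let $\delta=(\kappa\mu-v)/4$, which is positive by (2). Let $A$ be any cluster and let $w$ attain $\Phi(A)$. There are two cases.

**Contact far from the axis.** Suppose $|w-a|\ge\gamma^{-5}$. Then $|\nabla\rho(w)|^2\ge1-\gamma^2$, and Proposition 5 gives $\mathcal L\Phi(A)\ge\varepsilon(\kappa\mu-O(\gamma))$. Fix $\gamma$, depending only on $q$, so small that in this case
$$\mathcal L\Phi(A)\ge\varepsilon(v+3\delta).$$

**Contact near the axis.** Suppose $|w-a|<\gamma^{-5}$. By symmetry there is a step $s$ with $h(s)=1$ and $\langle\nabla\rho(w),\bar s\rangle\le0$. By (5), the site $x=y_1+s$ has $\varphi_w(x)\ge M_1+\gamma/4$ and lies in the tube
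$$\mathcal T_a=\{x:|\bar x-a|\le2\gamma^{-5}\}.$$
Lemma 4 with $b=M_1$ gives $\mathrm{Es}_A(x)\ge1-e^{-\gamma^2/4}$. So sites are added to $\mathcal T_a$ at rate at least some $c_0>0$, depending only on $q$.

To combine the cases, put
$$B=\varepsilon(v+3\delta)/c_0,\qquad \Psi(A)=\Phi(A)+B\,|A\cap\mathcal T_a|.$$
Both summands are non-decreasing under growth. Hence
$$\mathcal L\Psi(A)\ge\varepsilon(v+3\delta)\quad\text{for every cluster }A.$$

The jumps of $\Psi$ lie in $[0,2D+B]$. Choose $\lambda>0$ so that $1-e^{-\lambda z}\ge\lambda z\,\frac{v+2\delta}{v+3\delta}$ on this interval. Then
$$\exp\big\{-\lambda[\Psi(A_t)-\Psi(A_0)-\varepsilon(v+2\delta)t]\big\}$$
is a nonnegative local supermartingale, and hence a supermartingale. Markov's inequality gives
$$\mathbb P\big(\Psi(A_t)-\Psi(A_0)\le\varepsilon(v+\delta)t\big)\le e^{-\lambda\varepsilon\delta t}.\tag{11}$$

By (4), $\Psi(A_0)\ge-|a|-\gamma^{-4}-2D$. By (4) and Lemma 3, $\Phi(A_t)\le\varepsilon(v+\delta/3)t$ outside an event of exponentially small probability. So if $|a|\le\varepsilon\delta t/3$ and $t$ is large, (11) shows that
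$$B\,|A_t\cap\mathcal T_a|\ge\tfrac23\varepsilon\delta t-|a|-\gamma^{-4}-2D\ge\tfrac14\varepsilon\delta t,\tag{12}$$
again outside an event of exponentially small probability.

None of the constants depends on $a$. By a union bound, with probability at least $1-e^{-ct}$, inequality (12) holds for all lattice points with $|a|\le\varepsilon\delta t/3$, and $A_t$ has radius $O(t)$. There are order $t^{d-1}$ such points $a$, and each site lies in boundedly many tubes. On this event, therefore,
$$c_1t^d\le|A_t|\le C_1t^d$$
for constants $c_1,C_1>0$.

Apply this at $t_-=(N/C_1)^{1/d}$ and $t_+=(N/c_1)^{1/d}$. On the two good events, $A_{t_-}\subseteq\mathcal C_N\subseteq A_{t_+}$. The second inclusion gives statement 1, and the first together with (12) gives statement 2. ∎

## 6. Finite layered graphs: proof of Theorem 2

Notation in this section is independent of Sections 2–5.

Let $X_l$ be the number of occupied vertices in layer $l$, and let $Y_l=\sum_{i\ge l}X_i$. Freeze the process at $t_f$. Before $t_f$, the next unstopped path meets an occupied vertex of layer $l$ with probability $X_l/N_l$. This is necessary for halting in layer $l+1$, and sufficient for halting above layer $l$. Hence, given the past,
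$$\mathbb P(X_{l+1}\text{ increases})\le\frac{X_l}{N_l}=\frac{Y_l-Y_{l+1}}{N_l}\le\mathbb P(Y_{l+1}\text{ increases}).\tag{13}$$
The first inequality is used in [CF, FP], and a version of the second appears in [FP].

Iterate the first inequality, starting from $X_{j+1}(t)\le t$. Every layer contains an occupied vertex at time $t_f$, so for $j<i$,
$$\mathbb P(t_f\le t)\le\mathbb EX_i(t)\le\frac{t^{i-j}}{(i-j)!\prod_{j<l<i}N_l}.\tag{14}$$

For upper bounds we proceed in stages. A stage is also declared complete if the process finishes. Two stages are used repeatedly.

- *Opening.* After $\sum_{l\le j}N_l+\lceil\tau\rceil$ particles, $Y_{j+1}\ge\tau$.
- *Closing.* Once $Y_i\ge1$, the expected remaining time is at most $\sum_{l\ge i}N_l$, by (13).

By log-concavity, every superlevel set of $(N_l)$ is an interval. Write $I=\{l:N_l>\tau\}$ and $r=|I|$. Then $\prod_{l\in I}N_l=\tau^{r+1}$. Also $\max_lN_l\ge\tau$, so $T\ge\tau$.

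### Part (a)

Let $r'$ be the number of indices $0<l<k$ with $N_l\ge\tau/2$. The product of these $N_l$ is at least $\tau^{r'+1}2^{-r'}$. So (14) gives
$$\mathbb P(t_f\le t)\le\Big(\frac{2et}{(r'+1)\tau}\Big)^{r'+1}.$$
Once $N_l$ falls below $\tau/2$ on either side of its maximum, log-concavity makes it decrease by a factor at least $2^{1/(r'+1)}$ per step. Each such tail therefore sums to at most $(r'+1)\tau$, and $T\le4(r'+1)\tau$. This proves the probability bound.

For the expectation, suppose first that every $N_l\le2\tau$. The closing stage from $i=0$ then gives $\mathbb Et_f\le2T$. Otherwise write $\{l:N_l>2\tau\}=\{j+1,\dots,i-1\}$ and put
$$m_l=\prod_{p=l}^{i-1}\Big(1+\frac{N_p}{2\tau}\Big)\qquad(j<l\le i).$$
Then $m_i=1$ and $m_{j+1}\le\prod_{j<p<i}(N_p/\tau)\le\tau$. So the opening stage achieves $Y_{j+1}\ge m_{j+1}$.

While $Y_l\ge m_l$ and $Y_{l+1}<m_{l+1}$, each particle increases $Y_{l+1}$ with probability at least $m_{l+1}/(2\tau)$, by (13). At most $2m_{l+1}$ increases are needed, so $Y_{l+1}$ reaches $m_{l+1}$ in expected time at most $4\tau$. Adding the closing stage,
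$$\mathbb Et_f\le\sum_{l:\,N_l\le2\tau}N_l+2\tau+4\tau(i-j-1)\le6T.$$

### Part (b)

Write $I=\{j+1,\dots,j+r\}$. The hypothesis gives $\sum_{l\notin I}N_l=o(r\tau)$, so $T\sim r\tau$. It also gives $N_l\ge2\tau$ for all but $o(r)$ indices in $I$, so $\tau\to\infty$.

By (14), $\mathbb P(t_f\le t)\le\big(et/((r+1)\tau)\big)^{r+1}$. This proves the lower bound.

The opening and closing stages take expected time $o(r\tau)$, so it remains to cross $I$. Fix $\delta\in(0,1/2)$. By Stirling's formula we can choose an integer $K$, and then an integer $P\ge K$, such that
$$\theta=\frac{K}{(1-2\delta)eP}\quad\text{satisfies}\quad\binom PK\big((1-\delta)\theta\big)^K\ge2.\tag{15}$$
Let $\Delta=\lceil\theta\tau\rceil$. Divide $I$ into blocks of $K$ layers, the last possibly shorter, and allow $P\Delta$ particles for each block.

Consider a block of length $K'\le K$ starting at layer $l$. Count time from the start of this block's stage, and suppose that $Y_l(0)\ge c_0$. Define
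$$c_{i+1}=c_i\,\frac{(1-\delta)\Delta}{N_{l+i}+P\Delta}\qquad(0\le i<K').$$
We claim that, except with probability $O(1/\min_ic_i)$, either the process finishes or
$$Y_{l+i}(p\Delta)\ge c_i\binom pi\qquad(0\le i\le K',\ 0\le p\le P).\tag{16}$$

Use induction on $p$. The cases $i=0$ and $p<i$ are trivial. Assume (16) at time $p\Delta$, where $p<P$, and take $i\le p$ with $i<K'$. The next target for $Y_{l+i+1}$ is $c_{i+1}\binom{p+1}{i+1}\le Pc_{i+1}\binom pi$. Until this target is met, (13) shows that each particle increases $Y_{l+i+1}$ with probability at least
$$\binom pi\frac{c_i-Pc_{i+1}}{N_{l+i}}\ge\binom pi\frac{c_{i+1}}{(1-\delta)\Delta}.$$
By Pascal's rule, an increase of $c_{i+1}\binom pi$ in $\Delta$ trials suffices. Binomial domination and Chebyshev's inequality bound the failure probability by $1/(\delta^2c_{i+1})$. This proves the claim.

Start the first block with $c_0=\tau$. Start each later block with the value $c_K\binom PK$ from the block before. By (15), any constant $c_i$ attached to a layer $m\in\{j+1,\dots,j+r+1\}$ is at least a fixed positive multiple of
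$$2^{(m-j)/K}\,\tau\prod_{j<l<m}\frac{\tau}{N_l+P\Delta}\ \ge\ 2^{(m-j)/K}\prod_{l=m}^{j+r}\frac{N_l}\tau\ \prod_{l\in I}\Big(1+\frac{P\Delta}{N_l}\Big)^{-1}.$$
On the right, the first product is at least $2^{j+r-m-o(r)}$. The second is $e^{-o(r)}$ by hypothesis. So every $c_i$ is at least $2^{r/K-o(r)}$.

Hence all blocks succeed with high probability. We then have $Y_{j+r+1}\ge1$ after
$$\lceil r/K\rceil P\Delta=(1+o(1))\frac{r\tau}{(1-2\delta)e}$$
particles beyond the opening stage. Since $\delta$ was arbitrary, (b) follows.

### Part (c)

Here $N_l=\binom kl$. Put $N_*=2^k\sqrt{2/(\pi k)}$ and $x=l-k/2$. For $x=O(k^{2/3})$, Stirling's formula gives
$$\log(N_l/N_*)=-2x^2/k+O(k^{-1/3}).$$
For $\tau=N_*e^{-s}$ with $s$ of order $k^{1/3}$, the logarithm of the equation defining $\tau$ reads
$$\tfrac43s\sqrt{sk/2}=k\log2+O(k^{1/3}).$$
By monotonicity, the solution has $s=\frac12b^2k^{1/3}+O(k^{-1/3})$. Hence $r\sim\sqrt{2sk}\sim bk^{2/3}$.

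For $|x|\le r/4$ we have $\tau/N_l\le e^{-s/2}$. For $|x|\ge r/4$, consecutive layer sizes differ by a factor at least $1+ck^{-1/3}$. Summing geometric series gives
$$\sum_l\min(N_l/\tau,\tau/N_l)=O(k^{1/3})=o(r).$$
Part (b) now gives $t_f\sim r\tau/e$ in probability, which is the stated formula. ∎

## 7. What remains open

Theorem 1 identifies the scale of the cluster, but it does not prove convergence to a limit shape. Its proof uses the horizontal symmetry of $q$ and the numerical inequality (2). It does not cover weak drift, DLA without drift, or the oriented lattice with steps $\mathbf e_1,\dots,\mathbf e_d$ when $d\ge3$.
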